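\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelitemi}{$\triangleright$}
\DeclareMathOperator{\st}{star}
\DeclareMathOperator{\lk}{link}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Long Triangulated Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  For every $d\ge2$ and all large $n$ we build a triangulated $d$-sphere
  with $n$ vertices whose dual graph has diameter at least $dn/9$. Thus
  the linear Hirsch conjecture is false for simplicial spheres: no
  constant multiple of the number of vertices bounds their diameter. The
  examples of Walkup (1978), Santos (2012) and Criado and Santos (2022)
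  exceed the Hirsch bound only by factors close to~$1$.
\end{abstract}

\section{Introduction}

In 1978, Walkup~\cite{Walkup} showed that the Hirsch bound
\[
   \delta(d,n)\ \le\ n-d-1
\]
fails for the largest diameter $\delta(d,n)$ of the dual graph of a
simplicial PL $d$-sphere with $n$ vertices. Santos~\cite{Santos12} later
showed that it fails even for boundaries of convex polytopes. These
results leave room for the \emph{linear} Hirsch conjecture, whose version
for spheres asks for an absolute constant $c$ with
\[
   \delta(d,n)\ \le\ c\,n\qquad\text{for all $d$ and $n$};
\]
see~\cite{Santos13} for a survey. The best published examples that we
know, due to Criado and Santos~\cite{CS22}, only force $c$ to be at least
about $1.11$. We show that there is no such constant.

\begin{theorem}\label{thm:main}
  For every $d\ge2$ and all sufficiently large $n$,
  \[
     \delta(d,n)\ \ge\ \frac{d\,n}{9}.
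  \]
\end{theorem}

The reason is that the ratio $\rho(d)=\sup_n\delta(d,n)/n$ can be doubled.

\begin{theorem}\label{thm:double}
  $\rho(2e+1)\ge2\rho(e)$ for every $e\ge2$.
\end{theorem}

Our plan is borrowed from Pfeifle and Ziegler~\cite{PZ}. To fit many cells
on few vertices, they realize a complete graph on a surface of large
genus, and stack so many layers of it that they can afford the handlebodies
which close it up to a sphere. We also realize a dense graph in large genus
first, and pay for the topology by stretching. Each node of our graph
becomes a long $e$-sphere, and each edge becomes the join of two of them.
These joins fit together to form the boundary of a handlebody, and $N$ nodes
yield almost $2N$ times the diameter of one $e$-sphere.

The new difficulty is that closing up must not create shortcuts. We kill
the fundamental group along loops on which a height function is
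essentially constant. These loops are long, but a loop of length $L$ will
cost only $O(\sqrt L)$ vertices, so that stretching makes the cost
negligible.

We do not claim that our spheres are polytopal, and we do not estimate how
large $n$ has to be in terms of $d$. Theorem~\ref{thm:main} does not
decide the linear Hirsch conjecture for polytopes, nor the polynomial one
for spheres.

\section{Background}

The Hirsch bound holds for vertex decomposable complexes (Provan and
Billera~\cite{PB}), hence for $2$-spheres, and for all flag spheres
(Adiprasito and Benedetti~\cite{AB}). Walkup's counterexample has
dimension $27$. Smaller ones were found by Mani and Walkup~\cite{MW} in
dimension $11$ and by Criado and Santos~\cite{CS22} in dimension $8$. For
polytopes, Matschke, Santos and Weibel~\cite{MSW} exceed the bound by five
percent. Joins and connected sums turn such examples into infinite
families, but they essentially add up diameters and vertex numbers, so the
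ratio of the two stays bounded.

The classical upper bounds $2^dn$ of Larman~\cite{Larman} and
$n^{O(\log d)}$ of Kalai and Kleitman~\cite{KK} use only that the facets
containing any given face form a connected part of the dual graph.
Eisenbrand, H\"ahnle, Razborov and Rothvo\ss~\cite{EHRR} proved both in
an abstract model of layered set families, and gave an almost quadratic
lower bound in that model. Their families are not manifolds, but we owe to
them the idea of using the same blocks of vertices in many successive
stages. For the same model H\"ahnle proposed the upper bound $(d+1)(n-1)$;
see~\cite{Santos13}. Theorem~\ref{thm:main} shows that spheres come within
a constant factor of this value. If links may be disconnected, the problem
is quite different: $d$-dimensional pseudomanifolds can have diameter of
order $n^d$~\cite{CS17}.

\section{Definitions and notation}

Complexes are finite and simplicial. Balls, spheres, manifolds and
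homeomorphisms are PL. Two facets of a closed manifold are \emph{adjacent}
in the \emph{dual graph} if they share a ridge, and a \emph{gallery} is a
walk in this graph. We use the following standard facts~\cite{RS}. Two
$d$-balls that meet in a common $(d-1)$-ball of their boundaries form a
ball. Deleting the interior of a $d$-ball from a $d$-sphere leaves a ball.
The region between a $d$-ball and a $d$-ball in its interior is
$S^{d-1}\times[0,1]$. A homeomorphism between the boundaries of two balls
extends to the balls.

A \emph{height function} assigns integers to the facets so that the values
on adjacent facets differ by at most~$1$. The difference of any two of its
values is a lower bound for the diameter. Since a ridge of a closed
manifold lies in exactly two facets, we have the following
\emph{replacement rule}. Suppose that a closed manifold $M'$ arises from a
closed manifold $M$ by replacing some facets, all of height $c$, by new
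ones. Then giving height $c$ to the new facets yields a height function
on~$M'$.

Let $B$ be a ball, and let $C\subset\partial B$ be a ball of dimension
$\dim B-1$, called the \emph{front}. To \emph{push} a vertex $v\in C$ to a
new vertex $v'$ is to attach the cone $v'*\st_Cv$ to $B$. The result is a
ball. Its boundary contains the new front, which is $C$ with $v$ renamed
to $v'$. The only other new boundary facets are the \emph{side facets}
$v'*\sigma$, where $\sigma$ is a facet of $\partial C$ containing $v$.
Repeated pushing thus builds a triangulated stack of prisms over~$C$,
pinched at the vertices that are never pushed.

Finally, let $F_0,\dots,F_L$ be a gallery of distinct facets in a closed
manifold $M$, with ridges $R_s=F_{s-1}\cap F_s$. Glue disjoint copies
$\tilde F_s$ of these facets along copies $\tilde R_s$ of these ridges
only. This gives a ball $U$, the \emph{unfolding} of the gallery, and a
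simplicial map $\psi:U\to M$. The interior faces of $U$ are the
$\tilde F_s$ and the $\tilde R_s$. If $M_0$ denotes $M$ without the faces
$F_s$ and $R_s$, then $M$ is obtained by attaching $U$ to $M_0$ along
$\psi|_{\partial U}$.

\section{The ingredients of the construction}

\subsection{Schedules}

A \emph{schedule} of length $T\ge2$ is a finite simple graph whose edges,
called \emph{meetings}, are labeled by \emph{times} $1,\dots,T$, each
time being used, such that
\begin{enumerate}
\item[(S1)] the times at each node are distinct and form an interval of
  integers;
\item[(S2)] for $1\le t<T$, the meetings at times $t$ and $t+1$ form a
  connected graph.
\end{enumerate}

\begin{example}
  The complete graph $K_4$ has the schedule
  $12\mid13,\,24\mid14,\,23\mid34$ of length~$4$.
\end{example}

\begin{proposition}\label{prop:schedule}
  For every $q\ge1$ there is a schedule of length $2q^2$ with
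  $q^2+3q+1$ nodes.
\end{proposition}

\begin{proof}
  We start with an infinite graph on nodes $a_i$ and $b_i$, $i\in\Z$.
  Let $a_i$ meet $a_j$ at time $i+j$ whenever $0<|i-j|\le2q$. In addition,
  let $a_i$ meet $b_{\lceil t/(2q)\rceil}$ at each of the two times $t=2i$
  and $t=2i+2q+1$. These two partners are different, so the graph is
  simple. The times at $a_i$ are $2i-2q,\dots,2i+2q+1$, and those at $b_i$
  are $2q(i-1)+1,\dots,2qi$, each occurring once. This is (S1).

  The meetings between $a$-nodes at times $2m$ and $2m+1$ form the path
  \[
     a_m,\ a_{m+1},\ a_{m-1},\ \dots,\ a_{m+q},\ a_{m-q},
  \]
  and the two other meetings at these times contain $a_m$ and $a_{m-q}$,
  respectively. At times $2m-1$ and $2m$ we get the path
  \[
     a_m,\ a_{m-1},\ a_{m+1},\ \dots,\ a_{m-q},\ a_{m+q}.
  \]
  Here the two other meetings share their $b$-node, and one of them
  contains $a_m$. This is (S2). Both properties survive if we keep only
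  the times $1,\dots,2q^2$. The nodes still in use are $a_{-q},\dots,
  a_{q^2+q}$ and $b_1,\dots,b_q$.
\end{proof}

\begin{remark}
  Labelings with (S1) are the \emph{interval edge colorings} of Asratian
  and Kamalian~\cite{AK}. Petrosyan~\cite{Petrosyan} showed that they can
  use $(2-o(1))N$ colors on $N$ nodes. We gave a separate construction
  because we also need (S2).
\end{remark}

The \emph{succession graph} $G$ of a schedule has the meetings as its
nodes. Two meetings are joined if they have a common endpoint and
consecutive times.

\begin{proposition}\label{prop:cycles}
  The graph $G$ is connected. It contains cycles $\gamma_1,\dots,\gamma_g$,
  each confined to the times $t-1,t,t+1$ for some $1\le t<T$, such that
  attaching a disk along each $\gamma_r$ gives a contractible space.
\end{proposition}

\begin{proof}
  By (S1) and (S2), the subgraph $G_t$ induced on the times $t$ and $t+1$
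  is connected. Let $G_0$ be a single node of $G_1$. For $t=1,\dots,T-1$,
  add the edges of $G_t$ one by one, in such an order that $G_{t-1}$
  together with the added edges of $G_t$ stays connected. Each edge either
  reaches a node not seen before, or closes a cycle within this connected
  graph. In the second case record one such cycle. A recorded cycle
  consists of the new edge and earlier ones. So in the reverse order the
  attached disks can be collapsed, each from its new edge, and a tree
  remains.
\end{proof}

\subsection{Stretching a sphere}

\begin{proposition}\label{prop:stretch}
  Let $S$ be an $e$-sphere, $e\ge2$, with $n_0$ vertices and diameter
  $\delta_0$. There is a constant $\Delta$ such that for each $\ell\ge2$
  there is an $e$-sphere $X$ with $\ell n_0+2$ vertices, each in at most
  $\Delta$ facets, with the following property. Two vertices $p^-,p^+$ of
  $X$, its \emph{poles}, have disjoint stars at distance at least
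  $\ell\delta_0$ in the dual graph, and their links are boundaries of
  $e$-simplices.
\end{proposition}

\begin{proof}
  Let $F^-$ and $F^+$ be facets of $S$ at distance $\delta_0$. Take $\ell$
  disjoint copies of $S$. Connect the facet $F^+$ of each copy to the facet
  $F^-$ of the next one by connected sums with two opposite facets of the
  boundary of a cross polytope. Subdivide the first $F^-$ and the last
  $F^+$ stellarly by new vertices $p^-$ and $p^+$. Give height
  $(r-1)\delta_0+\dist(F^-,F)$ to the facet $F$ of the $r$-th copy, height
  $r\delta_0$ to the facets of the $r$-th cross polytope, and heights $0$
  and $\ell\delta_0$ to the stars of $p^-$ and $p^+$. This is a height
  function.
\end{proof}

By the replacement rule, stellar subdivision of a facet does not decrease
the diameter. So we can fill the gaps between the vertex numbers
$\ell n_0+2$, and obtain
\begin{equation}\label{eq:limit}
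   \lim_{n\to\infty}\delta(e,n)/n\ =\ \rho(e).
\end{equation}

\subsection{Handlebodies}

The tree condition below resembles the one used by Datta and
Singh~\cite{DS} to assemble manifolds from single simplices.

\begin{proposition}\label{prop:handlebody}
  Let a complex $A$ be the union of $(d+1)$-balls $B_a$, indexed by the
  nodes of a connected graph $\Gamma$. Assume that
  \begin{enumerate}
  \item[\rm(i)] for each edge $ab$ of $\Gamma$, the intersection
    $B_a\cap B_b$ is a $d$-ball in the boundaries of both, and the
    $d$-balls of different edges have no common facet;
  \item[\rm(ii)] for each nonempty face $\tau$ of $A$, the nodes $a$ with
    $\tau\in B_a$ induce a tree in $\Gamma$.
  \end{enumerate}
  Then $A$ is a handlebody with a $0$-handle for each node and a
  $1$-handle for each edge of $\Gamma$. In particular,
  $\pi_1(\partial A)\cong\pi_1(A)\cong\pi_1(\Gamma)$ for $d\ge3$.
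\end{proposition}

\begin{proof}
  Start with disjoint copies of the $B_a$ and glue them along one edge of
  $\Gamma$ at a time. As the graphs in (ii) are connected, the final result
  is $A$. When we come to the edge $ab$, both copies of $B_a\cap B_b$ still
  lie in the boundary, by (i). They are also disjoint: otherwise two copies
  of some face would already be identified along a path from $a$ to $b$,
  and $ab$ would close a cycle forbidden by (ii). Identifying two disjoint
  $d$-balls in the boundary has the same effect as attaching a $1$-handle.
\end{proof}

The class of a loop that passes from ball to ball through the $d$-balls
in (i) is that of the corresponding closed walk in $\Gamma$. To recognize
a sphere we use a standard consequence of the PL $h$-cobordism theorem.

\begin{theorem}\label{thm:hcob}
  \textup{(see \cite{RS})} A compact contractible PL manifold of dimension
  at least $6$ with simply connected boundary is a PL ball.\hfill$\Box$
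\end{theorem}

\subsection{Tunnels}

Next we bring the two ends of a long gallery close together. Coning over
its unfolding would create double edges, because a gallery may leave a
vertex and return to it. Instead we line the gallery with a second one,
which winds through a sphere with many facets and few vertices. For this
sphere we take a join of cycles; compare the use of joins of paths by
Nevo, Santos and Wilson~\cite{NSW}.

\begin{proposition}\label{prop:tunnel}
  Fix an odd $d\ge3$ and an integer $w\ge1$, and let $L$ be sufficiently
  large. Let $F_{-1},F_0,\dots,F_{L+1}$ be a gallery of distinct facets in
  a closed $d$-manifold $M$, with $F_r\cap F_s=\emptyset$ for $|r-s|>w$.
  Using $O(\sqrt L)$ new vertices, one can replace $F_0,\dots,F_L$ by new
  facets so that the resulting complex $M'$ is homeomorphic to $M$, and
  $F_{-1}$ is joined to $F_{L+1}$ by a gallery through at most $2^{d+1}$
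  new facets. The homeomorphism fixes the retained facets and takes this
  gallery to a path homotopic to the given one, with fixed endpoints.
\end{proposition}

\begin{proof}
  Let $\psi:U\to M$ be the unfolding of $F_0,\dots,F_L$. We call the
  vertices of $U$ \emph{old}.

  \emph{The second gallery.} Write $d=2k-1$, and let $m$ be the least
  positive integer with
  \[
     J\ :=\ 2k\,m(m+1)-1\ \ge\ dL.
  \]
  Then $m=\Theta(\sqrt L)$, and $J\le2dL$ for large $L$. Let $Q$ be the
  join of $k$ cycles, numbered $0,\dots,k-1$, where cycle $0$ has length
  $2m$ and the others have length $2m+2$. This is a $d$-sphere with
  $O(\sqrt L)$ vertices. For $r\in\Z$ and $0\le i<k$, let $z_{rk+i}$ be
  vertex $r$ of cycle $i$, read modulo the length of that cycle. The
  sequence $(z_j)$ has period $J+1$, and
  \begin{equation}\label{eq:far}
     z_j\ne z_{j'}\qquad\text{for }0<|j-j'|<2km.
  \end{equation}
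  The set $Z_j=\{z_j,\dots,z_{j+d}\}$ is a facet of $Q$. Indeed, for
  $j=rk+i$ it consists of the edge $\{r+1,r+2\}$ in the cycles before $i$,
  and the edge $\{r,r+1\}$ in the others. From $Z_j$ we can recover $j$
  modulo $J+1$: the last cycle gives $r$ modulo $2m+2$, parities then give
  $i$, and cycle $0$ gives $r$ modulo $2m$. Hence $Z_0,\dots,Z_J$ are
  distinct, and $Z_J=Z_{-1}$. Let $\phi:P\to Q$ be the unfolding of
  $Z_0,\dots,Z_{J-1}$. It has vertices $y_0,\dots,y_{J+d-1}$, with
  $\phi(y_j)=z_j$.

  \emph{The stack.} Take the boundary of a $d$-dimensional cross polytope
  with opposite facets $\tilde R_1$ and $\{y_0,\dots,y_{d-1}\}$, and delete
  the facet $\tilde R_1$. Call this $(d-1)$-ball $C$. Start with the cone
  over $C$ from the vertex in $\tilde F_0\setminus\tilde R_1$, with front
  $C$, and go through $L$ \emph{phases}. A phase consists of at least $d$
  and at most $2d$ pushes, with $J$ pushes in all. Each of them pushes the
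  $y_j$ of smallest index in the front to $y_{j+d}$. Between the phases $s$
  and $s+1$, push the vertex in $\tilde R_s\setminus\tilde R_{s+1}$ to the
  vertex in $\tilde R_{s+1}\setminus\tilde R_s$. After the last phase,
  attach the cone over the front from the vertex in
  $\tilde F_L\setminus\tilde R_L$.

  We obtain a $d$-ball $U'$. During phase $s$ the front has boundary
  $\partial\tilde R_s$. Thus pushing a $y_j$ creates no side facets, while
  the push between the phases $s$ and $s+1$ creates the ridges of
  $\tilde F_s$ other than $\tilde R_s$ and $\tilde R_{s+1}$. With the two
  cones this gives $\partial U'=\partial U$. No $\tilde R_s$ is a face of
  $U'$, so the faces of $U'$ with only old vertices form $\partial U$.
  Those without old vertices form $P$, which therefore lies in the interior
  of $U'$. All other faces of $U'$ are called \emph{mixed}.

  \emph{The topology.} Let $Q_0$ be $Q$ without the images of the interior
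  faces of $P$. Delete the interior of $P$ from $U'$, attach the rest to
  $Q_0$ along $\phi|_{\partial P}$, and call the result $U''$. The part we
  attached is homeomorphic to $\partial P\times[0,1]$, that is, to a collar
  of $\partial P$ in $P$. So $U''$ is homeomorphic to $Q$ without the
  interior of a smaller, embedded copy of $P$. Thus $U''$ is a ball with
  boundary $\partial U$. Define $M'$ by attaching $U''$ instead of $U$ to
  $M_0$ along $\psi|_{\partial U}$. The identity of $\partial U$ extends to
  a homeomorphism $U''\to U$, which induces a homeomorphism $M'\to M$.

  \emph{$M'$ is simplicial.} The cells of $M'$ are the faces of $M_0$, the
  faces of $Q_0$, and the mixed faces. Each has distinct vertices, since
  $\psi$ and $\phi$ are injective on facets. We must show that different
  mixed faces get different vertex sets in $M'$.

  Every phase replaces all the $y_j$ in the front. So for each $j$ there is
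  an $s(j)$ such that $y_j$ occurs in no phase other than $s(j)$ and
  $s(j)+1$, and all old neighbors of $y_j$ lie in $\tilde F_{s(j)}$.
  Suppose that two mixed faces have the same image. Let $y_j$ be a vertex
  of one of them, and let $y_{j'}$ be the vertex of the other with
  $z_j=z_{j'}$. Then $F_{s(j)}$ and $F_{s(j')}$ share a vertex, so
  $|s(j)-s(j')|\le w$ and $|j-j'|\le d+2d(w+2)$. For large $L$,
  \eqref{eq:far} forces $j=j'$. Hence the two faces contain the same
  $y_j$. Their old vertices then lie in a single $\tilde F_s$, on which
  $\psi$ is injective, so the faces are equal.

  \emph{The short gallery.} The first and the last cone of the stack each
  have $2^d-1$ facets and a connected dual graph. The first contains a facet
  adjacent to $F_{-1}$ and a facet with the ridge
  $\{z_0,\dots,z_{d-1}\}$. The last contains a facet adjacent to $F_{L+1}$
  and a facet with the ridge $\{z_J,\dots,z_{J+d-1}\}$. Both ridges lie in
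  the facet $Z_J=Z_{-1}$ of $Q_0$. This gives the required gallery. It
  crosses the ball $U''$ between the same two boundary ridges as the given
  gallery crosses $U$, so the two paths are homotopic.
\end{proof}

\subsection{Surgery along short loops}

\begin{proposition}\label{prop:surgery}
  For $d\ge3$ and $b\ge1$ there is a constant $c(d,b)$ with the following
  property. Consider closed galleries of total length at most $b$ in an
  orientable closed $d$-manifold $M$. Then surgery on disjoint circles
  homotopic to them can be performed by replacing only facets of these
  galleries, with at most $c(d,b)$ new vertices.
\end{proposition}

\begin{proof}
  Let $K$ be the complex generated by the facets of the galleries. The
  relative interiors of these facets and of the ridges that the galleries
  cross form an open set $V$ in $M$. Its complement $K_0$ in $K$ is a
  subcomplex. By general position, the galleries are homotopic to disjoint
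  circles in $V$. By orientability, these have disjoint regular
  neighborhoods $N_r\cong S^1\times B^{d-1}$ in $V$.

  We can make the $N_r$ subcomplexes without subdividing $K_0$. Indeed, a
  derived subdivision relative to $K_0$ makes $K_0$ an induced subcomplex.
  A derived subdivision near $K_0$, with new vertices close to $K_0$,
  ensures that no simplex meets both $K_0$ and some $N_r$. Then subdivide
  the simplices disjoint from $K_0$ as needed, and extend by joins.

  Now replace each $N_r$ by $B^2\times S^{d-2}$. Every triangulation of the
  boundary of a compact PL manifold extends to the
  manifold~\cite{Armstrong}, and a relative derived subdivision makes the
  boundary an induced subcomplex. So the result is simplicial. All choices
  can be made to depend only on the isomorphism type of $K$ with its
  galleries, and there are finitely many such types.
\end{proof}

\section{Long triangulated spheres}

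\begin{proof}[Proof of Theorem~\ref{thm:double}]
Put $d=2e+1\ge5$. Fix an $e$-sphere $S$ with $n_0$ vertices and diameter
$\delta_0$, and a schedule of length $T$ with $N$ nodes and succession graph
$G$. Let $X$ be the sphere of Proposition~\ref{prop:stretch}. We let
$\ell\to\infty$; constants may depend on $S$ and on the schedule, but not
on~$\ell$.

Choose a shortest gallery $E_{-1},E_0,\dots,E_{H+1}$ from $\st p^-$ to
$\st p^+$. Then $H\ge\ell\delta_0-2$ and $H=O(\ell)$, and $E_0,\dots,E_H$
contain no pole. The ridges $R^-=E_{-1}\cap E_0$ and $R^+=E_H\cap E_{H+1}$
are facets of $\Lambda^-=\lk p^-$ and $\Lambda^+=\lk p^+$. The height function
\[
   h(E)\ =\ \min\big\{\max\{\dist(E,\st p^-)-1,\,0\},\,H\big\}
\]
on $X$ equals $0$ on $\st p^-$ and $H$ on $\st p^+$, and $h(E_a)=a$ for
$0\le a\le H$. Call the vertices in the stars of the poles \emph{private},
and all other vertices of $X$ \emph{shared}.

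\begin{itemize}
\item \emph{The sheets.} Each node $i$ of the schedule gets one copy of
  the shared vertices, its \emph{block}. For a meeting $s=ij$, let $X_i$
  and $X_j$ be copies of $X$ that use the blocks of $i$ and $j$, with new
  private vertices that belong to $s$ alone. In the join $X_i*X_j$,
  subdivide stellarly the four edges between poles. No face contains two of
  these edges. The resulting $d$-sphere $S_s$ is the \emph{sheet} of $s$.
  Let $B_s$ be a cone over it. The apex and the four subdivision vertices
  also count as private vertices of $s$.

  In $S_s$ the four poles are pairwise nonadjacent, so their stars, the
  \emph{doors}, have no common facets. The two doors for the node $i$ are
  \[
     D^\pm_{s,i}\ =\ \st p_j^\pm\ =\ p_j^\pm*\Lambda_j^\pm*\hat X_i,
  \]
  where $\hat X_i$ is $X_i$ with its poles renamed to the two subdivision
  vertices adjacent to $p_j^\pm$. The shared vertices of $D^\pm_{s,i}$ are
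  exactly those of block $i$.

\item \emph{The connectors.} Consider an edge of $G$, say between $s=ij$
  at time $t$ and $s'=ik$ at time $t+1$. Put $D=D^+_{s,i}$ and
  $D'=D^-_{s',i}$. Choose an isomorphism $\theta:D\to D'$ that is the
  natural one between the two copies of $\hat X_i$, and takes $p_j^+$ to
  $p_k^-$, $\Lambda_j^+$ to $\Lambda_k^-$, and $R_j^+$ to $R_k^-$. It fixes
  the shared vertices. Start with the ball $p_k^-*D$, with front
  $p_k^-*\partial D$, and push each private vertex $u$ of $\partial D$ to
  $\theta(u)$, in any order. The resulting $(d+1)$-ball $W$ is the
  \emph{connector}. Its boundary consists of $D$, $D'$ and the side facets.

  Sending each $\theta(u)$ back to $u$ defines a simplicial retraction
  $\pi:W\to D$, and $\theta\pi$ retracts $W$ onto $D'$. So $D$ and $D'$ are
  induced in $W$, whence $W\cap B_s=D$ and $W\cap B_{s'}=D'$. Each side
  facet is mapped by $\pi$ onto a facet $\sigma$ of $\partial D$. The side
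  facets over a given $\sigma$ form a gallery of at most $d$ facets that
  leads from the ridge $\sigma$ to the ridge $\theta(\sigma)$. We call it
  the \emph{column} over $\sigma$.

  Since $R_k^-$ has $e\ge2$ vertices, we may compose $\theta$ with a
  transposition of two of them, which reverses the orientation of $D'$. We
  orient all $B_s$, and use this freedom to make the orientations extend
  over all connectors.

\item \emph{The handlebody.} Let $A$ be the union of all $B_s$ and all
  connectors. These balls are indexed by the nodes of the graph $\Gamma$
  obtained by subdividing each edge of $G$ once. We have checked condition
  (i) of Proposition~\ref{prop:handlebody}. For (ii), let $\tau$ be a
  nonempty face.
  \begin{enumerate}
  \item[(a)] If $\tau$ has private vertices of two meetings, it lies only
    in the connector between them.
  \item[(b)] If $\tau$ has private vertices of exactly one meeting $s$,
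    it lies in $B_s$, and otherwise only in connectors next to $B_s$.
  \item[(c)] If $\tau$ has no private vertex and meets two blocks $i$ and
    $j$, it lies only in $B_{ij}$, because two nodes meet at most once.
  \item[(d)] If $\tau$ is contained in block $i$, it lies in the $B_s$
    with $i\in s$ and in the connectors between the doors for $i$. By (S1)
    these form a path.
  \end{enumerate}
  So $A$ is an orientable handlebody, homotopy equivalent to $G$. Its
  boundary $M$ is a closed $d$-manifold with $N\ell n_0+O(1)$ vertices. The
  facets of $M$ are the side facets of the connectors and the facets of the
  sheets outside the doors that carry a connector.

\item \emph{The heights.} If $s=ij$ takes place at time $t$, give the
  facet $E*E'$ of $X_i*X_j$ the height
  \[
     tH+h(E)+h(E'),
  \]
  and let subdivided facets pass their height on to their parts. This is a
  height function on $S_s$. Each $\theta$ preserves heights: a facet of $D$
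  or $D'$ whose part in $\hat X_i$ corresponds to $E$ has height
  $(t+1)H+h(E)$. Give the column over $\sigma$ the common height of the
  facet of $D$ containing $\sigma$ and the facet of $D'$ containing
  $\theta(\sigma)$.

  We claim that this is a height function on $M$. Let $\tau$ be a ridge of
  $M$. Suppose first that $\tau$ lies in a sheet $S_s$. It has $2e+1$
  vertices, too many for case (d), so it falls under (b) or (c). A facet of
  $M$ containing $\tau$ is thus a facet of $S_s$, or belongs to a column
  that ends in $\tau$. In both cases it has the height of one of the two
  facets of $S_s$ that contain $\tau$, and these differ by at most $1$. If
  $\tau$ lies in no sheet, it falls under (a). Both facets containing it
  are then side facets of one connector. Their images under $\pi$ contain
  $\pi(\tau)$, which has at least $d-1$ vertices. So they are equal or
  adjacent facets of $\partial D$, and the claim follows.

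  The heights $H$ and $(T+2)H$ both occur in $M$, at the facets $E_0*E_0$
  at time $1$ and $E_H*E_H$ at time $T$.

\item \emph{The horizontal loops.} Call the facets $E_a*E_b$ with
  $a,b\in\{0,H\}$ the \emph{corners} of a sheet. A sheet at time $t$ has two
  corners of height $(t+1)H$. They are joined in $M$ by the \emph{diagonal}
  \[
     E_0*E_H,\ \ E_1*E_H,\ \ E_1*E_{H-1},\ \ E_2*E_{H-1},\ \ \dots,\ \ E_H*E_0,
  \]
  whose $2H+1$ facets have height $(t+1)H$ or $(t+1)H+1$. A sheet at time
  $t-1$ or $t+1$ has one corner of height $(t+1)H$.

  For $s=ij$ and $s'=ik$ at consecutive times and $a\in\{0,H\}$, the column
  over $E_a*R_j^+$ leads from the corner $E_a*E_H$ of $S_s$ to the corner
  $E_a*E_0$ of $S_{s'}$. Take $a=H$ if the times are $t-1,t$, and $a=0$ if
  they are $t,t+1$. In both cases the column and the two corners have
  height $(t+1)H$. Consequently, a cycle $\gamma_r$ of
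  Proposition~\ref{prop:cycles} with times in $\{t-1,t,t+1\}$ is
  represented by a closed gallery made of $O(1)$ corners, columns and
  diagonals, in which all heights are $(t+1)H$ or $(t+1)H+1$.

  Replace every height $x$ by $x-\lceil x/H\rceil$. We still have a height
  function. It now takes the constant value $(t+1)(H-1)$ on this closed
  gallery and on all diagonals at time $t$, and it attains the values
  $H-1$ and $(T+2)(H-1)$.

\item \emph{Closing up.} Two facets of $X$ with a common vertex have
  distance less than $\Delta$. Since the $E_a$ form a shortest gallery,
  every diagonal satisfies the hypothesis of
  Proposition~\ref{prop:tunnel} with $w=2\Delta+1$ and $L=2H-2$. Different
  diagonals have no common facet, so we can apply the proposition to each
  in turn. This costs $O(\sqrt\ell)$ vertices and gives a new triangulation
  of $\partial A$, to which the height function extends by the replacement
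  rule. The $\gamma_r$ are now represented by closed galleries of constant
  height and of length $O(1)$.

  For each $t$, apply Proposition~\ref{prop:surgery} to those of these
  galleries that have height $(t+1)(H-1)$. Galleries for different $t$ have
  no common facet, so these surgeries do not interfere. They cost $O(1)$
  vertices, and the height function extends once more. Call the resulting
  manifold $\Sigma$.

  It is the boundary of a manifold $A^+$ obtained from $A$ by attaching a
  $2$-handle for each $\gamma_r$. By Proposition~\ref{prop:cycles}, $A^+$
  is contractible. As $d\ge5$, the group $\pi_1(\Sigma)$ is the quotient of
  $\pi_1(\partial A)\cong\pi_1(G)$ by the normal closure of the $\gamma_r$,
  and so it is trivial. By Theorem~\ref{thm:hcob}, $\Sigma$ is a PL
  $d$-sphere.
\end{itemize}

\noindent
The sphere $\Sigma$ has at most $N\ell n_0+O(\sqrt\ell)$ vertices. Its
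height function shows that its diameter is at least
$(T+1)(H-1)\ge(T+1)(\ell\delta_0-3)$. Letting $\ell\to\infty$, we get
\[
   \rho(2e+1)\ \ge\ \frac{T+1}{N}\cdot\frac{\delta_0}{n_0}.
\]
By Proposition~\ref{prop:schedule} the first factor can be made arbitrarily
close to $2$, and the supremum of the second factor over all $S$ is
$\rho(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  A chain of $m$ octahedra glued along opposite facets is bounded by a
  $2$-sphere with $3m+3$ vertices, whose two end triangles have distance
  $2m+1$. Hence $\rho(2)\ge2/3$, and Theorem~\ref{thm:double} gives
  \[
     \rho(5)\ge\tfrac43,\qquad\rho(11)\ge\tfrac83,\qquad\dots,\qquad
     \rho(3\cdot2^s-1)\ \ge\ \tfrac23\cdot2^s.
  \]
  Suspension adds two vertices and does not decrease the diameter, so
  $\rho$ is nondecreasing by~\eqref{eq:limit}. Given $d\ge2$, choose the
  largest $s$ with $3\cdot2^s\le d+1$. Then $3\cdot2^{s+1}\ge d+2$, and
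  therefore
  \[
     \rho(d)\ \ge\ \tfrac23\cdot2^s\ \ge\ \frac{d+2}{9}\ >\ \frac d9.
  \]
  The theorem now follows from~\eqref{eq:limit}.
\end{proof}

\begin{remark}
  Every closed connected PL $d$-manifold has triangulations that satisfy
  the same bound. Take the connected sum of a fixed triangulation with a
  long sphere, and use the replacement rule.
\end{remark}

\end{document}
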